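\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Din}{D_{in}}
\newcommand{\Dout}{D_{out}}
\newcommand{\HH}{\mathcal{H}^{n-1}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\MB}{\mathcal{M}}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Regularity of the motion by curvature and capacity]{Almost everywhere regularity for the motion of sets by curvature and derivative of capacity potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove partial regularity for the flat flows and the minimal barriers of the evolution $V=u_\nu^2-H$, where $u$ is the capacity potential of the moving set. In every dimension, the free boundary is a classical solution on an open dense set, which contains almost all of the reduced boundary of $\{u>0\}$. No unit density, convergence of energies, convexity or genericity is assumed.
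\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

This paper concerns the regularity of a nonlocal geometric flow after it has developed singularities. Let $n\ge2$, let $\Din\subset\subset\Dout$ be smooth bounded open sets in $\R^n$, and let $\phi$ be smooth and positive on $\overline{\Din}$. We consider sets $\Din\subset\Omega(t)\subset\Dout$ with outward normal velocity
\begin{equation}\label{flow}
V=u_\nu^2-H .
\end{equation}
Here $H$ is the mean curvature, positive for balls. The function $u(\cdot,t)$ is the capacity potential: it equals $\phi$ on $\overline{\Din}$, is harmonic in the rest of $\Omega(t)$, and vanishes outside. Formally, \eqref{flow} is the gradient flow of the area-Dirichlet integral of Athanasopoulos-Caffarelli-Kenig-Salsa \cite{ACKS}.

Cardaliaguet-Ley \cite{CL} developed a theory of viscosity solutions for such laws. Yu \cite{Yu} proved that smooth solutions exist for a short time, and continued them past singularities in two ways. \emph{Flat flows} are limits of the minimizing movements of Almgren-Taylor-Wang \cite{ATW} and Luckhaus-Sturzenhecker \cite{LS}. \emph{Minimal barriers} are defined, following De Giorgi, by comparison with smooth solutions. The regularity of both was left as an open problem in \cite{Yu}. Caffarelli-Yu \cite{CY} showed that no singularity forms in the plane if $\Din$ is a disc, $\phi=1$ and the initial curve moves inward. We know of no earlier regularity theorem for general data.

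The mean curvature flow shows where the difficulty lies. Brakke's theorem \cite{Brakke,KT,DGS} gives smoothness almost everywhere under the assumption of \emph{unit density}, which says that sheets of the interface do not pile up. This holds for almost every level set of a viscosity solution \cite{ES4}. De Gennaro-Stuvard \cite{DS} recently proved that flat flows of the perimeter give Brakke flows for $n\le7$, with unit density if the initial entropy is below two. For \eqref{flow} there is a second difficulty. The potential is only known to be bounded, so at scale $r$ the term $u_\nu^2$ could have size $r^{-2}$, against $r^{-1}$ for the curvature. It cannot be treated as a lower order force.

We show that partial regularity nevertheless holds for \eqref{flow}, with no assumption on the multiplicity. Given an open set $\Omega\subset\R^n\times(0,\infty)$, let $A(t)$ be the positive phase of the potential of $\Omega(t)$, that is, the union of the components of $\Omega(t)$ that meet $\Din$. The \emph{free boundary} is $\{(x,t):x\in\partial A(t)\cap\Dout\}$. We call one of its points \emph{regular} if, in a space-time neighborhood and after a rotation,
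$$\Omega(t)=A(t)=\{x_n<g(x',t)\},$$
where $g$ and all its spatial derivatives are Lipschitz in $(x',t)$, and \eqref{flow} holds at all points of the graph for almost every $t$. We do not ask for more regularity in time, since a change of topology far away can make the potential jump.

\begin{thm}\label{main}
Let $E(t)$ be any flat flow starting from a set of finite perimeter $E_0$ with $\Din\subset\subset E_0\subset\subset\Dout$. There is an open set $\Omega\subset\Dout\times(0,\infty)$ such that $\Omega(t)=E(t)$ up to a null set and $\HH(\partial\Omega(t))\le C$ for every $t>0$, and the following hold.
\begin{enumerate}
\item The regular points are open and dense in the free boundary.
\item For almost every $t$, $\HH$-almost every point of $\partial A(t)\cap\Dout$ is either regular or a point of Lebesgue density zero for $A(t)$.
\end{enumerate}
In particular, for almost every $t$, almost every point of the reduced boundary of $A(t)$ in $\Dout$ is regular.
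\end{thm}

The theorem rests on a pointwise criterion. Let $\Gamma$ be the space-time limit of the boundaries of the approximate flows. It contains $\partial\Omega(t)$ for every $t>0$, and also any sheets that cancel in the $L^1$ limit. We say that $\Gamma$ is \emph{twice differentiable} at $p\in\Gamma$ if, in suitable coordinates centered at $p$, all points of $\Gamma$ near $p$ satisfy
\begin{equation}\label{twice}
x_n=\tfrac12\,x'\cdot Bx'+bt+o(|x'|^2+|t|)
\end{equation}
for some symmetric matrix $B$ and number $b$. This allows any number of sheets and any topology within the error term.

\begin{thm}\label{point}
Suppose that $\Gamma$ is twice differentiable at $(x,t)$, where $x\in\Dout$, and that $A(t)$ has positive upper density at $x$. Then $(x,t)$ is regular.
\end{thm}

The reason is a shielding effect. Suppose the interface fills a thin layer. Then the slope of $u$ at the top of the layer is smaller than at the bottom by a definite fraction, however thin the layer is. The bottom therefore catches up with the top, and the layer collapses to a single graph. For the mean curvature flow there is no such mechanism.

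Our last result carries this over to the second weak formulation.

\begin{thm}\label{barrier}
Let $\Dout=\R^n$, and let $E_0\supset\overline{\Din}$ be a bounded open set with $\HH(\partial E_0)<\infty$. For $t>0$ the minimal barrier starting from $E_0$ is open in space-time and is a limit of minimizing movements, in the sense of Definition \ref{limit}. Its slices $\Omega(t)$ satisfy $\HH(\partial\Omega(t))\le C$, and statements (1) and (2) of Theorem \ref{main} hold.
\end{thm}

Several of our tools come from elsewhere. The collapse of the layer is proved by the two-point method of Ishii-Lions \cite{IL}, applied here to the discrete scheme. It plays the role of Caffarelli's theorem that flat free boundaries are Lipschitz \cite{Caf}. To verify \eqref{twice} almost everywhere we touch $\Gamma$ with balls, as Savin \cite{Savin}, Santilli \cite{San} and Kolasi\'nski-Santilli \cite{KS} do in elliptic problems. We also need a version of Brakke's clearing-out lemma. Having no monotonicity formula, we derive it from the fact that distance functions are supersolutions of the heat equation \cite{ESS}. That a nonzero pressure can prevent higher multiplicity is known in min-max theory \cite{ZZ}, by a different argument.

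Section 2 collects facts about one step of the scheme, and Section 3 studies its limits. Theorems \ref{point}, \ref{main} and \ref{barrier} are proved in Sections 4, 5 and 6.

Some questions remain. We do not bound the dimension of the singular set, and we do not know whether the free boundary points of density zero are negligible. We also say nothing about components that are cut off from $\Din$, where \eqref{flow} is the plain mean curvature flow.

\section{The minimization}

\subsection{Notations and preparations}
We write $x=(x',x_n)$, $K=\overline{\Din}$ and $D=\Dout\setminus K$. The slice of a space-time set $S$ at time $t$ is $S(t)$. We use the cylinders
$$Q_r(x,t)=B_r(x)\times(t-r^2,t+r^2),\qquad Q_r^-(x,t)=B_r(x)\times(t-r^2,t].$$
For $\Din\subset E\subset\Dout$ let
$$J(E)=\Per(E)+\min\Big\{\int|\nabla u|^2:\ u\in H^1_0(\Dout),\ u=\phi\text{ on }K,\ u=0\text{ a.e. off }E\Big\}.$$
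Fix a time step $h>0$ and put $t_k=kh$. In an \emph{approximate flow} \cite{Yu}, each $E_k$ minimizes
$$E\mapsto J(E)+\frac1h\int_E d_{k-1},$$
where $d_{k-1}$ is the signed distance to $\partial E_{k-1}$, negative in $E_{k-1}$. Its potential $u_k$ satisfies $0\le u_k\le\max\phi$ and is subharmonic outside $K$. Sets and potentials are extended as constants on $[t_k,t_{k+1})$. A \emph{flat flow} is an $L^1$ limit of approximate flows with the same $E_0$ as $h\to0$. Comparing $E_k$ with $E_{k-1}$ gives
\begin{equation}\label{energy}
J(E_k)+\sum_{i\le k}\int\omega_i\le J(E_0),\qquad\text{where }\ \omega_i=\frac{|d_{i-1}|}{h}\chi_{E_i\Delta E_{i-1}}.
\end{equation}
The scheme is invariant under $(x,t,u,h)\mapsto(x/r,\,t/r^2,\,u/\sqrt r,\,h/r^2)$. In local statements we use this scaling, as well as translations and rotations.

\begin{lem}\label{balls}
For small $h$ the following hold up to null sets.
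\begin{enumerate}
\item All $E_k$ contain the $\delta_0$-neighborhood of $K$, where $\delta_0>0$ depends only on $K$, $\min\phi$ and $\dist(K,\partial E_0)$.
\item If $B_r(x)\subset E_{k-1}$ and $r^2\ge8nh$, then $B_s(x)\subset E_k$ for $s^2=r^2-4nh$.
\item If $B_{2r}(x)\cap K=\emptyset$, $r/2\le s\le r$ and $B_s(x)\cap E_{k-1}=\emptyset$, then $B_{s-C_rh}(x)\cap E_k=\emptyset$.
\item If $\Dout=B_{2R}$, $E_0\subset B_R$ and $R$ is large, then $E_k\subset B_R$ for all $k$.
\end{enumerate}
\end{lem}

\begin{proof}
By the divergence theorem, adding or removing a ball of radius $s$ increases the perimeter by at most $n/s$ times the volume added or removed. In (2), adding $B_s(x)$ thus changes the energy by at most $(n/s-(r-s)/h)|B_s(x)\setminus E_k|$, and the coefficient is negative.

For (1) we argue as in \cite[Proposition 3.9]{Yu}. Let $B_\theta(z)\subset\Din$ be an interior ball of fixed radius, and assume inductively that $B=B_{\theta+\delta_0}(z)\subset E_{k-1}$. Let $w$ equal $\min\phi$ on $B_\theta(z)$, vanish outside $B$, and be harmonic in between. Replace $(u_k,E_k)$ by $(\max\{u_k,w\},E_k\cup B)$. The distance term does not increase, and the Dirichlet energy drops by $\int|\nabla(w-u_k)_+|^2\ge c\delta_0^{-2}|B\setminus E_k|$. For small $\delta_0$ this forces $|B\setminus E_k|=0$.

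In (3) and (4), let $G$ be $B_{s-C_rh}(x)$ or $\R^n\setminus B_R$, respectively. Let $w$ be the radial function that vanishes on $G$, equals $\max\phi$ outside $B_{2r}(x)$ (respectively on a fixed ball containing $K$), and is harmonic in between. Let $p$ be its slope on $\partial G$. Passing to $(\min\{u_k,w\},E_k\setminus G)$ changes the Dirichlet energy by at most
$$2p\int_{\partial G}u_k-\int_G|\nabla u_k|^2 .$$
In (3) we have $\int_{\partial G}u_k\le\int_G(|\nabla u_k|+Cu_k/r)$. So $J$ increases by at most $C(r)|E_k\cap G|$, while the distance term drops by at least $C_r|E_k\cap G|$. It suffices to take $C_r>C(r)$. In (4) we have $\int_{\partial G}u_k\le\int_G|\nabla u_k|$ and $p\le C/R$. The Dirichlet energy increases by at most $p^2|E_k\cap G|$, while the perimeter drops by at least $\frac{n-1}{2R}|E_k\cap G|$.
\end{proof}

\subsection{The equation of one step}
We need the regularity of $E_k$ only for fixed $h$. The argument is that of \cite{DV,DLPV}.

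\begin{lem}\label{EL}
For $k\ge1$ the set $E_k$ can be taken open, $u_k$ is Lipschitz and harmonic in $E_k\setminus K$, and $E_k$ is an almost minimizer of the perimeter in $\Dout$. If a ball touches $\partial E_k$ at $x\in\Dout$ from either side, then near $x$ the boundary is $C^2$ and
\begin{equation}\label{el}
v_k:=\frac{d_{k-1}}{h}=P_k^2-H_k,
\end{equation}
where $P_k=|\nabla u_k|$ is taken from inside and $H_k$ is the mean curvature.
\end{lem}

\begin{proof}
Constants here depend on $h$. Enlarging a set does not raise the Dirichlet energy, so $\Per(E_k)\le\Per(X)+C|X\setminus E_k|$ for $E_k\subset X\subset\Dout$. This gives the usual density estimate for the complement, so that $E_k$ has an open representative and $u_k\in H^1_0(E_k)$. It also shows that a smooth domain touching $\partial E_k$ from inside has mean curvature at least $-C$ there. Hence $\rho=\dist(\cdot,\R^n\setminus E_k)$ satisfies $\Delta\rho\le C$ in $E_k$. Comparison with a multiple of the superharmonic function $1-e^{-C\rho}$ shows that $u_k$ is Lipschitz.

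Cutting off $u_k$ near a ball $B_r$ that meets $\partial E_k$ now costs $Cr^n$. Thus $\Per(E_k)\le\Per(X)+Cr^n$ if $X\Delta E_k\subset\subset B_r\subset\Dout$ and $r$ is small. By \cite{Tam}, the boundary is $C^{1,1/2}$ near any point where a blow-up is a half-space. This includes points touched by a ball. The first variation and Schauder estimates give \eqref{el}.
\end{proof}

Let $X_k$ denote either $\overline{E_k}$ for all $k$, or $\R^n\setminus E_k$ for all $k$, and let $\rho_k=\dist(\cdot,X_k)$. This function is locally semiconcave outside $X_k$. So upper bounds on $\Delta\rho_k$ that hold almost everywhere there also hold in the sense of distributions.

\begin{lem}\label{heat}
Let $k\ge2$. For almost every $y\notin X_k$ whose nearest point $x\in X_k$ lies in $\Dout$,
$$\Delta\rho_k(y)\le\frac{\rho_k(y)-\rho_{k-1}(y)}{h}+\omega_k(y)+R_k(y),$$
where $R_k(y)=P_k(x)^2$ if $X_k=\overline{E_k}$, and $R_k=0$ otherwise.
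\end{lem}

\begin{proof}
The quantity $\Delta\rho_k(y)$ is at most the mean curvature of $X_k$ at $x$. By \eqref{el} this is at most $R_k-\tilde d(x)/h$, where $\tilde d=\pm d_{k-1}$ is the signed distance to $X_{k-1}$. Now use $-\tilde d(x)\le\rho_k(y)-\tilde d(y)$ and $\tilde d(y)\ge\rho_{k-1}(y)-h\omega_k(y)$.
\end{proof}

Finally we record that slopes are semicontinuous at touching points.

\begin{lem}\label{slope}
Let $u^j\ge0$ be continuous and subharmonic near $x$, with $u^j(x_j)=0$ and $x_j\to x$. Let $P_j$ be the derivative of $u^j$ at $x_j$ in the unit direction $-\nu_j$, where $\nu_j\to\nu$. Fix $r>0$ and a function $w$ with $w(y)=P\,((x-y)\cdot\nu)_++o(|y-x|)$.
\begin{enumerate}
\item If $u^j=0$ on $B_r(x_j+r\nu_j)$ and $u^j\le w+o(1)$ uniformly near $x$, then $\limsup P_j\le P$.
\item If $u^j$ is harmonic in $B_r(x_j-r\nu_j)$ and $u^j\ge w-o(1)$ locally uniformly in $B_r(x-r\nu)$, then $\liminf P_j\ge P$.
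\end{enumerate}
\end{lem}

\begin{proof}
For (1), compare $u^j(x_j+sy)/s$ with the harmonic function, in the part of $B_1$ outside the rescaled ball, that vanishes on that ball and equals $P(-y\cdot\nu)_++\varepsilon$ on $\partial B_1$. Its slope at the origin tends to $P$ as $j\to\infty$, $s\to0$ and $\varepsilon\to0$. For (2), work inside the rescaled ball with the data $(-Py\cdot\nu-\varepsilon)_+$.
\end{proof}

\section{Limits of approximate flows}

\subsection{The interface}
To cover minimal barriers we let the data vary. Consider approximate flows $(E^j,u^j)$ with steps $h_j\to0$ and boundary data $\lambda_j\phi$, where $\lambda_j\to1$. Assume that the initial sets contain a fixed neighborhood of $K$ and have energy at most $J_0$. When we work with the steps of one flow, we drop $j$ and write $E_k$, $u_k$ and $h$.

Along a subsequence, the sets $\bigcup_k\partial E_k\times\{t_k\}$ converge in the sense of Kuratowski to a relatively closed set $\Gamma\subset\R^n\times(0,\infty)$, and
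$$\big(|D\chi_{E^j(t)}|+|\nabla u^j|^2dx\big)\,dt\rightharpoonup\mu,\qquad\mu(\R^n\times I)\le J_0|I|.$$
Suppose a compact cylinder misses $\Gamma$. For large $j$, each of its slices lies entirely inside or entirely outside $E^j(t)$. A switch would cost $c/h$ in \eqref{energy}, so the same alternative holds at all times. After a diagonal argument, the complement of $\Gamma$ is therefore the disjoint union of two open sets $\Omega$ and $Z$. Compact subsets of $\Omega$ are eventually inside $E^j$, and those of $Z$ are eventually outside.

\begin{defi}\label{limit}
Such a triple $(\Omega,\Gamma,Z)$ is called a \emph{limit flow}.
\end{defi}

We fix a limit flow until the end of Section 5. Let $u(\cdot,t)\in H^1_0(\Omega(t))$ be the potential of $\Omega(t)$. The set $A=\bigcup_tA(t)\times\{t\}$ is open. By Harnack's inequality, $u^j$ is eventually bounded below by a positive constant on each compact subset of $A$.

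\begin{lem}\label{test}
Let $p=(x,t)\in\Gamma$ with $x\in\Dout$. Let $G$ be a $C^2$ moving domain with $x\in\partial G(t)$, having velocity $V_G$ and mean curvature $H_G$ at $p$.
\begin{enumerate}
\item If $\Omega\cup\Gamma\subset\overline G$ in $Q_r^-(p)$, there are boundary points of $E^j$ converging to $p$, with exterior touching balls, whose slopes satisfy $V_G+H_G\le\liminf P_j^2$.
\item If $G\subset\Omega$ in $Q^-_r(p)$, there are such points with interior touching balls and $V_G+H_G\ge\limsup P_j^2$.
\end{enumerate}
The radius of the balls depends only on $r$ and the $C^2$ norm of $G$, and the normals converge to that of $G$.
\end{lem}

\begin{proof}
Write $G=\{\eta<0\}$ with $\nabla\eta\ne0$. Choose discrete boundary points, at times $t_N$, that converge to $p$. Maximize $\eta(y,t_k)-|y-x|^4-(t-t_k)^2$ over $y\in\overline{E_k}\cap\overline{B_{r/2}}(x)$ and $t-r^2/2\le t_k\le t_N$. The maximum points converge to $p$. The sublevel set through the maximum point locally contains $E_k$ at time $t_k$ and $E_{k-1}$ at time $t_{k-1}$. Hence $H_k\ge H_G-o(1)$ and $v_k\ge V_G-o(1)$, and \eqref{el} gives (1). The proof of (2) is symmetric.
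\end{proof}

\subsection{A density estimate}

\begin{prop}\label{density}
If $p\in\Gamma$ and $Q_r^-(p)\subset D\times(0,\infty)$, then $\mu(Q_r^-(p))\ge c(n)r^{n+1}$.
\end{prop}

\begin{proof}
Take $p=0$ and $r=5$. Choose points of $\partial E_N$ tending to $0$, with $t_N\to0$. Put
$$e=\mu(Q_5^-),\qquad e_k=\Per(E_k;B_4)+\int_{B_4}|\nabla u_k|^2,$$
and let $\tau>0$ be small. By averaging we find $l$ with $\tau/2\le t_N-t_l\le\tau$ such that, with $\delta_k=\sqrt{t_k-t_l}$,
$$e_{l+1}+\sum_{k=l+1}^N\frac{he_k}{\delta_k}\le C_\tau e+o(1).$$
By the relative isoperimetric inequality, one of the two choices of $X_k$ satisfies $|X_{l+1}\cap B_4|\le Ce_{l+1}$. With this choice define
$$\beta(s)=(1-s)_+^2,\qquad\Phi_k=\beta(\rho_k/\delta_k)\ \text{ for }k>l,\qquad\Phi_l=0 .$$

Consider a point of $B_1$ where $0<\rho_k<\delta_k$, and write $s=\rho_k/\delta_k$ and $\sigma=\rho_{k-1}/\delta_k$. Lemma \ref{heat} gives
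$$-\Delta\Phi_k\le-\frac{2}{\delta_k^2}+\frac{\beta'(s)(\sigma-s)}h+\frac2{\delta_k}(\omega_k+R_k).$$
By convexity, $\beta'(s)(\sigma-s)\le\beta(\sigma)-\Phi_k$. Moreover $\beta(\sigma)-\Phi_{k-1}\le2(1-\delta_{k-1}/\delta_k)\le2h/\delta_k^2$. Therefore
\begin{equation}\label{sub}
\frac{\Phi_k-\Phi_{k-1}}h-\Delta\Phi_k\le\frac2{\delta_k}(\omega_k+R_k)\chi_{\{\rho_k<\delta_k\}}\quad\text{in }B_1\setminus X_k .
\end{equation}
On $X_k$ we have $\Phi_k-\Phi_{k-1}\le2\rho_{k-1}/\delta_{k-1}\le2\sqrt h\,\omega_k$ if $k\ge l+2$.

Next we estimate $R_k$ when $X_k=\overline{E_k}$. Let $y\in B_1$ and $\rho=\rho_k(y)<\delta_k$. The function $u_k$ is subharmonic and vanishes on $B_\rho(y)$. A radial barrier and the Poincar\'e inequality give
$$R_k(y)^{1/2}\le\frac C\rho\sup_{B_{2\rho}(y)}u_k\le\frac{C}{\rho^n}\int_{B_{3\rho}(y)}|\nabla u_k|.$$
By the maximal function theorem, the integral of $R_k$ over these $y$ is at most $Ce_k$.

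Let $\zeta=(1-|x|^2)_+^{n+2}$, so that $|\Delta\zeta|\le\zeta/\tau+C\tau^{n/2}$ by Young's inequality. Test \eqref{sub} with $\zeta\min\{\rho_k/s,1\}$ and let $s\to0$. The resulting boundary term is at most
$$\frac2{\delta_k}\limsup_{s\to0}\frac{|\{0<\rho_k<s\}\cap B_1|}{s}\le\frac{Ce_k}{\delta_k},$$
by the lower density bound for almost minimizers at small scales. Thus $I_k=\int\Phi_k\zeta$ satisfies
$$I_k-I_{k-1}\le\frac h\tau I_k+Ch\tau^{n/2}+\frac{Che_k}{\delta_k}+C\sqrt h\int\omega_k,$$
with the additional term $|X_{l+1}\cap B_1|$ when $k=l+1$. Gronwall's inequality and \eqref{energy} give $I_N\le C\tau^{n/2+1}+C_\tau e+o(1)$. On the other hand $\rho_N(0)\to0$, so $I_N\ge c\tau^{n/2}$. Fixing $\tau$ small, we obtain $e\ge c(n)$.
\end{proof}

\begin{cor}\label{finite}
For every $t>0$ we have $\HH(\Gamma(t)\cap\Dout)\le CJ_0$, and $E^j(t)\to\Omega(t)$ in $L^1$.
\end{cor}

\begin{proof}
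We have $\mu(\R^n\times(t-r^2,t])\le J_0r^2$. So for small $r$, a $2r$-separated subset of a compact part of $\Gamma(t)\cap\Dout$ has at most $CJ_0r^{1-n}$ points. This proves the bound. In particular $|\Gamma(t)|=0$, which gives the convergence.
\end{proof}

\subsection{Convergence of the potentials}

\begin{prop}\label{pot}
Along a subsequence, $u^j(\cdot,t)\to u(\cdot,t)$ in $L^1$ for almost every $t$.
\end{prop}

\begin{proof}
Take $X_k=\R^n\setminus E_k$, fix $T$ and a small $\delta>0$, and put $\rho_k^\delta=\min\{\rho_k,\delta\}$. Sums run over $2\le k\le T/h$. We first show that
\begin{equation}\label{var}
\sum_k\int|\rho_k^\delta-\rho_{k-1}^\delta|\le C(\delta+h).
\end{equation}
Comparing $E_k$ with $E_k\cup\{\rho_{k-1}>s\}$ gives, for almost every $s>0$,
$$\Per(E_k;\{\rho_{k-1}>s\})\le\HH(\{\rho_{k-1}=s\}\setminus E_k).$$
Multiply by $2s$ and integrate to get $\int\rho_{k-1}^2\,d|D\chi_{E_k}|\le2h\int\omega_k$. By Cauchy-Schwarz and \eqref{energy}, $\sum_k\int\rho_{k-1}\,d|D\chi_{E_k}|\le C$.

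Suppose $0<\rho_k(y)<\min\{\delta,\rho_{k-1}(y)\}$, and let $x\in\partial E_k$ be a nearest point to $y$. Then $0<\rho_{k-1}(y)-\rho_k(y)\le\rho_{k-1}(x)$. So $v_k(x)<0$, and $H_k(x)>0$ by \eqref{el}. The normal map $(x,s)\mapsto x-s\nu$ has Jacobian $\prod(1-s\kappa_i)$, where $\kappa_i$ are the principal curvatures. At $s=\rho_k(y)$ its factors are nonnegative with mean at most $1$, so it is at most $1$. Hence
$$\int(\rho_{k-1}^\delta-\rho_k^\delta)_+\le\delta\int\rho_{k-1}\,d|D\chi_{E_k}|+h\int\omega_k ,$$
where the last term accounts for $X_k$. The signed increments telescope, so \eqref{var} follows.

If a nearest point to $y$ lies on $\partial\Dout$, then $\Delta\rho_k(y)\le C$. Together with Lemma \ref{heat} this gives $\Delta\rho_k\le(\rho_k-\rho_{k-1})_+/h+\omega_k+C$ in $E_k$. Testing with $(\delta-\rho_k)_+u_k^2$, we get
$$\int_{\{\rho_k<\delta\}}u_k^2\le\delta\int_{\{\rho_k<\delta\}}\big(2u_k|\nabla u_k|+Cu_k^2\big)+C\delta\int\Big(\frac{|\rho_k^\delta-\rho_{k-1}^\delta|}h+\omega_k\Big).$$
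After absorbing and summing,
\begin{equation}\label{hardy}
\sum_kh\int_{\{\rho_k<\delta\}}u_k^2\le C\delta(\delta+h).
\end{equation}

Let $\bar u$ be a weak limit of $u^j$ in $L^2(0,T;H^1)$, and let $\rho(\cdot,t)$ be the distance to $\R^n\setminus\Omega(t)$. Lemma \ref{balls}(2) gives $\rho_{k-1}^2\le\rho_k^2+8nh$. So if $0<\tau<\delta^2/(16n)$ and $\rho(x,t+\tau)<\delta/2$, the discrete distance at $(x,t)$ is eventually less than $\delta$. Letting $j\to\infty$ in \eqref{hardy} and then $\tau\to0$, we find
$$\int_0^T\int_{\{\rho<\delta/2\}}\bar u^2\le C\delta^2 .$$
By Fatou's lemma, for almost every $t$ the cut-offs of $\bar u(\cdot,t)$ at distance $\delta$ from $\partial\Omega(t)$ are bounded in $H^1$ along a sequence $\delta\to0$. Thus $\bar u(\cdot,t)\in H^1_0(\Omega(t))$. It equals $\phi$ on $K$ and is harmonic in $\Omega(t)\setminus K$, so $\bar u=u$.

Comparison with the potentials of smooth sets compactly contained in $\Omega(t)$ gives $\liminf u^j\ge u$ almost everywhere. With weak convergence, this yields convergence in $L^1$ of space-time.
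\end{proof}

\section{Flat interfaces}

We will use the following standard fact. For small $L$, the positive homogeneous harmonic function in the cone $\{x_n<\pm L|x'|\}$ that vanishes on its boundary has degree within $CL$ of $1$. Comparison with these functions is called a \emph{cone barrier}.

\subsection{Shielding}
In the next lemma, $u$ is only assumed subharmonic between the two graphs.

\begin{lem}\label{shield}
For every $N$ there are $\varepsilon,c>0$ with the following property. Let $0<\ell\le\varepsilon$, and let $f_\pm$ be $C^2$ functions on $\{|x'|<1\}$ with
$$|\nabla f_\pm|+\ell|D^2f_\pm|\le\varepsilon,\qquad f_-(0)=0,\qquad\ell\le f_+(0)\le2\ell .$$
Let $u\ge0$ be continuous and subharmonic in $B_1$, harmonic in $\{x_n<f_-\}$, and zero at the origin and in $\{x_n\ge f_+\}$. Assume $\sup u\le Nu(-e_n/2)$. Suppose $u$ has downward normal derivatives $P_-$ at the origin and $P_+$ at a point $(y',f_+(y'))$ with $|y'|\le\ell$. Then
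$$P_--P_+\ge c\,\frac{u(-\ell e_n)}{\ell}.$$
\end{lem}

\begin{proof}
We start with a growth estimate. Let $w\ge0$ be subharmonic in $B_1$, harmonic in $\{x_n<-\sigma\}$ and zero in $\{x_n>\sigma\}$, with $\sup w\le Nw(-e_n/2)$. If $\sigma$ is small depending on $N$, then $\sup_{B_{1/2}}w\le C_0w(-e_n/4)$ with $C_0=C_0(n)$. Indeed, a half-ball barrier gives $w\le C(\sup w)(\sigma-x_n)_+$ in $B_{3/4}$. So as $\sigma\to0$, the normalized functions subconverge uniformly to a positive harmonic function in a half-ball that vanishes on the flat side. For such a function the claim is the Carleson estimate. We may assume $N\ge C_0$ and iterate. This gives
$$\sup_{B_r}u\le Nu(-re_n/2)\quad\text{for dyadic }r\in[C_N\ell,1].$$

Suppose the lemma fails along a sequence with $\varepsilon,c\to0$. By the growth estimate and Harnack's inequality, the functions $u(\ell x)/u(-\ell e_n)$ are locally bounded. They subconverge in $L^1_{loc}$ to a subharmonic function $U$ with $U(-e_n)=1$. It is harmonic in $\{x_n<0\}$ and zero in $\{x_n>b\}$, where $b=\lim f_+(0)/\ell\in[1,2]$.

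By the Herglotz representation in the lower half-space, there is $\alpha\ge0$ such that $U\ge-\alpha x_n$ there, and $U(rx)/r\to-\alpha x_n$ locally uniformly as $r\to\infty$. The growth estimate then gives $U\le C(1+|x|)$, and the half-ball barrier on large balls gives $U\le C(b-x_n)_+$. Hence $U\le\alpha(b-x_n)_++o(|x|)$. By the Phragm\'en-Lindel\"of principle,
$$\alpha(-x_n)_+\le U\le\alpha(b-x_n)_+ .$$
In particular $\alpha>0$, so one of these inequalities is strict at $-e_n$. By Hopf's lemma, for some $c'>0$, either $U\ge(\alpha+c')(-x_n)_+$ near the origin, or $U\le(\alpha-c')(b-x_n)_+$ near the limit of the upper points.

Continuous upper bounds for $U$ hold for the sequence up to a locally uniform $o(1)$, by Hartogs' lemma. So Lemma \ref{slope} applies at both points, and the rescaled slopes satisfy $\liminf(P_--P_+)\ge c'$. This is a contradiction.
\end{proof}

\subsection{Collapse to a graph}

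\begin{prop}\label{collapse}
There is $c_0=c_0(n)>0$, and for each $N$ there is $c_N>0$, such that the following holds. Let $L,\Lambda,a>0$ satisfy $L\le c_0$ and $\Lambda+a^2\le c_0L$. Suppose $\overline{Q_4}\subset D\times(0,\infty)$. In $\overline{Q_4}$, suppose that $\{x_n<-L\}\subset\Omega$, $\{x_n>L\}\subset Z$, $u^j\le a$ for large $j$, and
\begin{equation}\label{layer}
y_n-x_n\le\tfrac L4|y'-x'|+\Lambda\quad\text{whenever }x\notin\Omega(t),\ y\notin Z(t).
\end{equation}
Assume also one of the following:
\begin{enumerate}
\item[(i)] $L\le c_N$, $L^2\le\Lambda\le c_Na^2$, and $u^j(-e_n,t)\ge a/N$ for $|t|\le16$ and large $j$;
\item[(ii)] $y_n-x_n\le\frac12|y'-x'|$ for all pairs as in \eqref{layer}.
\end{enumerate}
Then $y_n-x_n\le L|y'-x'|$ for all such pairs in $Q_1$.
\end{prop}

The conclusion says that $\Gamma$ is a single Lipschitz graph. Alternative (i) is the main case, and (ii) will be used to improve the flatness.

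\begin{proof}
\emph{Step 1: the contact.} Let $\eta(s)=L(s-s^{3/2}/6)$. On $(0,4]$ we have $L/2\le\eta'\le L$ and $\eta''=-Ls^{-1/2}/8$. Let $\langle z\rangle$ be a smooth function on $\R^{n-1}$ that equals $|z|$ for $|z|\ge1$, and lies between $\max\{|z|,1/2\}$ and $1$ otherwise. Define
$$\Theta(z,\ell)=\ell+\eta(\ell\langle z/\ell\rangle).$$
With $d=\max\{|z|,\ell\}\le4$ we have
$$\ell+\tfrac L2|z|\le\Theta\le\ell+Ld,\qquad|D(\Theta-\ell)|\le CL,\qquad|D^2\Theta|\le CL/d .$$
Fix $(\bar x,\bar t)\in Q_1$. For $0<\theta\le1$ put
$$q=|x'-\bar x'|^2+\bar t-t+\theta,\qquad\psi(x',t)=32\Lambda q^2 .$$
For $t\le\bar t$ we have $|\nabla\psi|\le C\Lambda q^{3/2}$, $|\psi_t|=64\Lambda q$, and $|D^2\psi|+|\nabla\psi|^2/\psi\le C\Lambda q$.

Fix $\theta_0>0$. We claim that for large $j$ and all $\theta\in[\theta_0,1]$,
\begin{equation}\label{two}
y_n-x_n<\Theta\big(y'-x',\psi(x',t_k)\big)\quad\text{for }x\notin E_k,\ y\in\overline{E_k},
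\end{equation}
in the range $|x'-\bar x'|\le1$, $|y'-\bar x'|\le2$, $|x_n|,|y_n|\le1$, $\bar t-1\le t_k\le\bar t$. The proposition follows from this: let $j\to\infty$, take $\bar x=x$, and let $\theta\to0$ and $\bar t\downarrow t$.

For large $j$, the discrete sets satisfy \eqref{layer} with $2\Lambda$ in place of $\Lambda$. So a pair violating \eqref{two} has $\psi+\frac L4|y'-x'|\le2\Lambda$. Hence $q\le1/4$, $|y'-x'|\le1/4$ and $|x_n|,|y_n|\le2L$, and the pair is well inside the range. If the claim fails, take the largest $\theta$ for which there is such a pair. For this $\theta$ the weak inequality holds throughout, with equality at some $(x,y,t_k)$. Write $z=y'-x'$ and $\ell=\psi(x',t_k)$.

Near these points $E_k$ contains the subgraph of $f_-$ and is contained in that of $f_+$, where
$$f_-(\xi)=y_n-\Theta(y'-\xi,\psi(\xi,t_k)),\qquad f_+(\xi)=x_n+\Theta(\xi-x',\ell).$$
The graphs pass through $x$ and $y$ respectively, and $|\nabla f_\pm|\le CL$. By Lemma \ref{EL}, $E_k$ is the subgraph of a $C^2$ function $g_-$ near $x$, and of $g_+$ near $y$. Let $v_-,P_-$ be the values of $v_k,P_k$ at $x$, and $v_+,P_+$ those at $y$. Then
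$$v_\pm=P_\pm^2+\tr\big(\mathbf a(\nabla g_\pm)D^2g_\pm\big),\qquad\mathbf a(p)=\frac1{\sqrt{1+|p|^2}}\Big(I-\frac{p\otimes p}{1+|p|^2}\Big).$$
There is an exterior ball of radius $cd$ at $y$. Together with a cone barrier it gives
\begin{equation}\label{upper}
P_+^2\le Ca^2d^{-CL}.
\end{equation}
In particular $v_+\le C_*$ and $v_-\ge-C_*$, where $C_*$ depends on $\theta_0$ and $\Lambda$ but not on $j$.

\emph{Step 2: the velocities.} We show that
\begin{equation}\label{gain}
v_--v_+\ge2|\nabla\psi||v_+|+200\Lambda q .
\end{equation}
The function $g_+(y')-g_-(x')-\Theta(y'-x',\psi(x',t_k))$ has a local maximum at our pair. Thus $|\nabla g_+-\nabla g_-|\le2|\nabla\psi|$, and for all $\xi_\pm\in\R^{n-1}$,
\begin{equation}\label{second}
D^2g_+[\xi_+]-D^2g_-[\xi_-]\le D^2\Theta[(\xi_+-\xi_-,\nabla\psi\cdot\xi_-)]+\Theta_\ell\,D^2\psi[\xi_-].
\end{equation}
Here brackets denote the value of a quadratic form. Let $\gamma=\pm2|\nabla\psi|$, with the sign of $v_+$, and put
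$$\sigma_+=\big((1+\gamma)\mathbf a(\nabla g_+)\big)^{1/2},\qquad\sigma_-=\mathbf a(\nabla g_-)^{1/2}.$$
Both matrices are close to the identity, and $|\sigma_+-\sigma_-|\le C|\nabla\psi|$. Sum \eqref{second} over $\xi_\pm=\sigma_\pm e_i$, for an orthonormal basis $e_i$ of $\R^{n-1}$. This gives
\begin{equation}\label{trace}
(1+\gamma)v_+-v_-\le(1+\gamma)P_+^2-P_-^2+C\Lambda q .
\end{equation}

Suppose first that $|z|>\ell$, so that $\Theta=\ell+\eta(|z|)$ nearby. Choose the basis with $\sigma_-e_1$ parallel to $z$, and for $i=1$ use $\xi_-=-\sigma_-e_1$ instead. Then $\xi_+-\xi_-$ has a component of length at least $1$ along $z$, and an orthogonal component of size $C|\nabla\psi|$. So we may add $\eta''(|z|)$ to the right side of \eqref{trace}. By \eqref{upper},
$$(1+\gamma)v_+-v_-\le(Ca^2-L/8)|z|^{-1/2}+C\Lambda q\le-200\Lambda q$$
if $c_0$ is small. This is \eqref{gain}.

Suppose next that $|z|\le\ell$. Then $y_n-x_n\ge\ell\ge|z|/2+16\Lambda\theta_0^2$, which under (ii) is impossible for large $j$. So assume (i). Since $|y'-\xi|+\psi(\xi,t_k)\ge\psi(y',t_k)\ge\ell/2$, we have $\ell|D^2f_\pm|\le CL$. Harnack's inequality gives $u_k(x-e_n/4)\ge ca/N$. Lemma \ref{shield} therefore applies in $B_{1/2}(x)$. Together with a cone barrier from below it yields
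$$P_--P_+\ge c(N)\,a\,\ell^{CL}.$$
Now $\ell\ge L^2q^2$. So for any fixed $C$ we have $\ell^{CL}\ge q^{1/2}/2$ once $L$ is small. Hence $P_-^2-P_+^2\ge c(N)a^2q$, while $|\gamma|P_+^2\le C\Lambda q$ by \eqref{upper}. Since $\Lambda\le c_Na^2$, \eqref{trace} again gives \eqref{gain}.

\emph{Step 3: the previous time.} We find $\xi\in\R^n$ with $|\xi|\le h\min\{|v_+|,C_*\}$ that has the following property. For each $\kappa\in[0,h(v_--v_+)]$ there are $\hat x\notin E_{k-1}$ and $\hat y\in\overline{E_{k-1}}$ with
$$\hat x'=x'+\xi',\qquad\hat y-\hat x=y-x+\kappa e_n .$$
Recall that $hv_-=d_{k-1}(x)$ and $hv_+=d_{k-1}(y)$. There are three cases.
\begin{itemize}
\item If $v_+\ge0$, let $\hat y=y+\xi$ be a nearest point of $\overline{E_{k-1}}$ to $y$, and let $\hat x=x+\xi-\kappa e_n$. Then $|\hat x-x|\le hv_-$.
\item If $v_-\le0$, let $\hat x=x+\xi$ be a nearest point of $\R^n\setminus E_{k-1}$ to $x$, and let $\hat y=y+\xi+\kappa e_n$. Then $|\hat y-y|\le h|v_+|$.
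\item If $v_+<0<v_-$, take $\xi=0$. Move $x$ down by at most $hv_-$, and $y$ up by at most $h|v_+|$.
\end{itemize}
By \eqref{gain} we may take $\kappa=2|\nabla\psi||\xi|+200\Lambda qh$. The weak form of \eqref{two} at time $t_{k-1}$ then gives
$$\kappa\le\Theta\big(z,\psi(x'+\xi',t_{k-1})\big)-\Theta(z,\ell)\le2|\nabla\psi||\xi|+128\Lambda qh+O(h^2).$$
Since $q\ge\theta_0$, this is false for large $j$.
\end{proof}

\subsection{Higher regularity}

\begin{prop}\label{smooth}
In the situation of Proposition \ref{collapse}, suppose that $0\in\Gamma$ and that $L$ is below a dimensional constant. Then near the origin $\Gamma$ is the graph of a function $g(x',t)$, which is Lipschitz together with all its spatial derivatives and satisfies \eqref{flow} for almost every $t$.
\end{prop}

\begin{proof}
By Proposition \ref{collapse}, $\Gamma$ is the graph of a function $g$ that is $L$-Lipschitz in $x'$. It is continuous because $\Gamma$ is closed.

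\emph{Step 1: improvement of flatness.} We claim that there are dimensional constants $r_0,\varepsilon_0,\kappa$ with the following property. Suppose a limit flow has $0\in\Gamma$ and, in $\overline{Q_4}$, satisfies (ii) and
$$\{x_n<-\varepsilon\}\subset\Omega,\qquad\{x_n>\varepsilon\}\subset Z,\qquad(u^j)^2\le\kappa\varepsilon,$$
where $\varepsilon\le\varepsilon_0$. Then $\Gamma\cap\overline{Q_{4r_0}}\subset\{|x\cdot\nu|\le\varepsilon r_0^{3/2}\}$ for a unit vector with $|\nu-e_n|\le C\varepsilon$.

To see this, take a sequence of such flows with $\varepsilon,\kappa\to0$. Apply Proposition \ref{collapse} with $\Lambda=2\varepsilon$ and $L=C\varepsilon$. It shows that $g/\varepsilon$ is uniformly Lipschitz in $x'$ for $|x'|<3/4$ and $|t|<1$. Suppose that a test function $\varphi$, from a bounded set in $C^2$, touches $g/\varepsilon$ from above in a backward cylinder of fixed size. The exterior balls in Lemma \ref{test} then have a fixed radius. So $P_j^2\le C\kappa\varepsilon$, and $\varphi_t-\Delta\varphi\le o(1)$ at the contact point. For contact from below we get the opposite inequality.

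Comparison with $\pm C(\delta+|x'-x_0'|^2/\delta)\pm C'(t-t_0)/\delta$, for each fixed $\delta$, now shows that the sequence $g/\varepsilon$ is also equicontinuous in time. Its limits are viscosity solutions of the heat equation, bounded by $1$ and zero at the origin. They are within $Cr_0^2$ of a linear function on $\overline{Q_{4r_0}}$, and the claim follows.

We return to the given flow. A cone barrier gives $u^j\le Car^{3/4}$ on $\overline{Q_{4r}}(p)$, for each $p\in\Gamma$ near the origin, each small $r$, and large $j$. After rescaling this reads $(u^j)^2\le CLr^{1/2}$. So the claim can be iterated with $\varepsilon=C_1Lr^{1/2}$ at scale $r$, where $C_1$ is a large dimensional constant. The rotations add up to at most $CL$, so (ii) persists. It follows that $\nabla g$ is $C^{1/2}$ in space and $C^{1/4}$ in time.

\emph{Step 2: the equation.} Let $\mathbf A(p)=\sqrt{1+|p|^2}\,\mathbf a(p)$ and
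$$f(x',t)=\sqrt{1+|\nabla g|^2}\;|\nabla u|^2(x',g(x',t),t).$$
By elliptic estimates, $f$ is bounded in $C^{1/2}$ in space, uniformly in $t$. Let $f^\varepsilon$ be its mollification in time, so that $\int\sup_{x'}|f^\varepsilon-f|\,dt\to0$. In a small cylinder in the variables $(x',t)$, let $w$ be the classical solution of
$$w_t=\tr(\mathbf A(\nabla g)D^2w)+f^\varepsilon,\qquad w=g\text{ on the parabolic boundary.}$$

Let $m_k$ be the maximum of $x_n-w(x',t_k)$ over the points of $\overline{E_k}$ with $|x_n|\le1/2$ and $x'$ in the closed base of the cylinder. Fix $\theta>0$, and consider a step with $m_k\ge\max\{\theta,m_{k-1}\}$. For large $j$ the maximum point $x$ stays away from the parabolic boundary. There $E_k$ lies under the graph of $w+m_k$. So $P_k$ is bounded independently of $j$, and with $S=\sqrt{1+|\nabla w|^2}$,
$$Sv_k\le SP_k^2+\tr(\mathbf A(\nabla w)D^2w).$$
The set $E_{k-1}$ lies under the graph of $w(\cdot,t_{k-1})+m_{k-1}$. The signed height of $x$ above this graph is $m_k-m_{k-1}+hw_t+o(h)$. Since $v_k$ is bounded above, this height is $O(h)$, and is then at most $hSv_k+o(h)$. Therefore
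$$\frac{m_k-m_{k-1}}h\le SP_k^2-f^\varepsilon+\tr\big((\mathbf A(\nabla w)-\mathbf A(\nabla g))D^2w\big)+o(1).$$

The right side is bounded. Consider a time $t$ at which $u^j(\cdot,t)\to u(\cdot,t)$, as in Proposition \ref{pot}. Any limit of these maximum points is an interior maximum of $g-w$ at time $t$, so $\nabla w=\nabla g$ there. By Hartogs' lemma and Lemma \ref{slope}, the upper limit of the right side is at most $\sup_{x'}|f-f^\varepsilon|$. Summing in $k$ and using Fatou's lemma, we get
$$g-w\le\theta+\int\sup_{x'}|f-f^\varepsilon|\,dt .$$
The same argument with the complement of $E_k$ and Lemma \ref{slope}(2) bounds $w-g$. Thus $w\to g$ uniformly as $\varepsilon\to0$. By the interior $W^{2,1}_p$ estimates, $g$ is a strong solution of
$$g_t=\tr(\mathbf A(\nabla g)D^2g)+f,$$
which is \eqref{flow}.

\emph{Step 3: bootstrap.} Suppose $g(\cdot,t)$ is bounded in $C^{m,1/2}$ for some $m\ge1$. Then so is $u(\cdot,t)$ up to the graph, and $\mathbf A(\nabla g)$ and $f$ are bounded in $C^{m-1,1/2}$. The interior Schauder estimates in the space variables hold for data that are only measurable in time \cite{Lieb}. So $g(\cdot,t)$ is locally bounded in $C^{m+1,1/2}$. By induction all spatial derivatives of $g$ are locally bounded. By the equation, so are their time derivatives.
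\end{proof}

\begin{proof}[Proof of Theorem \ref{point}]
Use the coordinates of \eqref{twice}, and let $\pi=\frac12x'\cdot Bx'+bt$. Near the origin, each of the two regions $\{\pm(x_n-\pi)>|x'|^2+|t|\}$ lies in $\Omega$ or in $Z$. By the density assumption one of them, say the lower one, has its slice at time $0$ in $A$. So there is a fixed $\rho>0$ such that, for small $|t|$, the closed ball of radius $\rho-C|t|$ about $-\rho e_n$ lies in $A(t)$, apart from the origin when $t=0$. Since $u^j\ge c$ near its center, a radial barrier gives
\begin{equation}\label{hopf}
u^j(x,t)\ge c\big(\rho-C|t|-|x+\rho e_n|\big)-o(1).
\end{equation}

Apply Lemma \ref{test}(2) to $\{x_n<\pi-\varepsilon(|x'|^2-t)\}$. By \eqref{hopf} and Lemma \ref{slope}, $\liminf P_j\ge c$. Letting $\varepsilon\to0$ we obtain $b\ge\tr B+c^2$. If the upper region were in $\Omega$ too, the same test from above would give $b\le\tr B$. So it lies in $Z$.

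A radial barrier from outside, together with \eqref{hopf}, now shows that for small $r$ and large $j$,
$$u^j\le C_1r\ \text{ on }\overline{Q_{4r}},\qquad u^j(-re_n,t)\ge r/C_1\ \text{ for }|t|\le16r^2 .$$
After rescaling by $r$, the set $\Gamma\cap\overline{Q_4}$ is within $o(r)$ of the graph of $r\pi$. Take
$$a=C_1\sqrt r,\qquad N=C_1^2,\qquad\Lambda=c_Na^2,\qquad L=C_2r,$$
with $C_2$ large and independent of $r$. For small $r$, all the hypotheses of Proposition \ref{collapse} hold with alternative (i). Proposition \ref{smooth} shows that $\Gamma$ is a smooth graph near the origin. The slices of its subgraph are connected and meet the balls above, so they lie in $A$.
\end{proof}

\section{Almost everywhere regularity}

For a Borel set $S\subset D\times(0,\infty)$ define
$$\mm(S)=\int\HH(S(t)\cap\Gamma(t))\,dt .$$
Let $\tilde\mu$ be a Radon measure and $O$ an open set. By Vitali's covering lemma, the set of $p\in O$ with $\limsup_{r\to0}r^{-n-1}\tilde\mu(Q_r(p))>\lambda$ has $\mm$-measure at most $C\tilde\mu(O)/\lambda$. We apply this to $\mu$ and to its restrictions, and use Proposition \ref{density}. It follows that $\mm\le C\mu$, that $\mu(Q_r(p))=O(r^{n+1})$ for $\mm$-almost every $p$, and that for each Borel set $S$,
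\begin{equation}\label{leb}
\mu(Q_r(p)\setminus S)=o(r^{n+1})\quad\text{for $\mm$-almost every }p\in S .
\end{equation}

\subsection{Touching balls}

\begin{defi}
Let $W$ be $\Omega$ or $Z$, and let $|\nu|=1$. A point $(x,t)\in\Gamma$ is \emph{$M$-touched by $W$ in the direction $\nu$} if
$$\{(y,s):(y-x)\cdot\nu>M(|y-x|^2+|s-t|)\}\subset W .$$
For a closed set $\Xi$ of directions, $T(W,\Xi,M)$ denotes the closed set of points that are $M$-touched by $W$ in a direction from $\Xi$. We put $T(W,\Xi)=\bigcup_{M\in\mathbb N}T(W,\Xi,M)$.
\end{defi}

\begin{lem}\label{contact}
Let $\kappa>0$ be small, $\overline{Q_4}\subset D\times(0,\infty)$, $0\in\Gamma$ and $|y_0|\le1$. Suppose that $\overline{B_{2\kappa}}(y_0)\times[-\kappa^3,0]\subset W$. If $W=Z$, suppose also that $u^j\le1$ in $Q_4$ for large $j$. Then there is a compact set $T\subset\Gamma\cap(B_3\times[-\kappa^3,0])$ with $\mm(T)\ge c_\kappa$ and the following property. For each $(x,t)\in T$ there is $y\in\overline{B_\kappa}(y_0)$ with
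$$\kappa\le|y-x|\le1+C\kappa,\qquad B_{|y-x|}(y)\subset W(t),$$
such that $(x,t)$ is $M_\kappa$-touched by $W$ in the direction of $y-x$.
\end{lem}

\begin{proof}
Choose points of $\partial E_N$ tending to $0$, with $t_N\to0$. For $y\in\overline{B_\kappa}(y_0)$ and $-\kappa^3\le t_k\le t_N$, let $\rho_k(y)=\dist(y,\partial E_k)\ge\kappa$. At a nearest point $x$, let $(\tilde v,\tilde H)$ be $(v_k,H_k)$ if $W=\Omega$, and $(-v_k,-H_k)$ if $W=Z$. With this orientation, the principal curvatures at $x$ are at most $1/\kappa$. If $W=Z$ and $x\in B_3$, then $P_k\le C/\kappa$. So as long as $x\in B_3$, equation \eqref{el} and the Lipschitz continuity of $d_{k-1}$ give
\begin{equation}\label{incr}
\frac{\rho_k(y)-\rho_{k-1}(y)}h\ge\tilde v\ge-\tilde H-\frac C{\kappa^2}\ge-\frac{C}{\kappa^2}.
\end{equation}
Backward induction from $k=N$ shows that $\rho_k(y)\le1+C\kappa$ and $x\in B_3$ throughout. The total variation of $k\mapsto\rho_k(y)$ is then at most $C$.

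By the weak type maximal inequality there is $b=b(\kappa)$ such that, for each $y$, at least half of the steps $k$ in the middle third of the time interval satisfy
\begin{equation}\label{good}
|\rho_i(y)-\rho_k(y)|\le b|t_i-t_k|\quad\text{for all }i .
\end{equation}
Let $Y_k$ be the set of $y$ satisfying \eqref{good}, and let $T_k\subset\partial E_k$ be the set of their nearest points. On $T_k$, \eqref{incr} bounds $\tilde H$ from below, so all principal curvatures are bounded by $C_\kappa$. The area formula for the normal map gives $|Y_k|\le C_\kappa\HH(T_k)$. Hence $\sum_kh\,\HH(T_k)\ge c_\kappa$.

Each point of $T_k$ is touched by a ball of radius $\kappa$. So at scale $\kappa$, the set $T_k$ lies on a bounded number of Lipschitz graphs, and $\HH(T_k\cap B_r)\le Cr^{n-1}$ for all balls of radius $r\le c\kappa$. A weak limit of the measures $\sum_k\HH|_{T_k}\otimes dt|_{[t_k,t_{k+1})}$ is therefore bounded by $C\mm$, and it has mass at least $c_\kappa$. Let $T$ be its support. For $(x,t)\in T$ we pass to the limit in \eqref{good}. We find $y$ such that $W(s)$ contains the ball of radius $|y-x|-b|s-t|$ about $y$ whenever $|s-t|<\kappa^3/3$. This implies the touching property.
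\end{proof}

\subsection{Second order expansions}

\begin{prop}\label{ae}
For $\mm$-almost every $p=(x,t)$, if $\Omega(t)$ has lower density at least $1/2$ at $x$, then $\Gamma$ is twice differentiable at $p$.
\end{prop}

\begin{proof}
\emph{Step 1: good scales.} We show that for almost every $p$ there are $M_0$ and a sequence $r\to0$ such that
\begin{equation}\label{slab}
\mu(B_{2r}(x)\times(t-\tau,t])\le M_0r^{n-1}\tau\quad\text{for all }\tau\le r^2 .
\end{equation}
Work in a compact subset of $D\times(0,\infty)$. Let $\Gamma_N$ be the set of $p\in\Gamma$ in it with $\mu(Q_r(p))\le Nr^{n+1}$ and $\HH(\Gamma(t)\cap B_r(x))\le Nr^{n-1}$ for all $r<1/N$. These sets cover almost all points. For small $r$, Proposition \ref{density} lets us cover $\Gamma_N$ by $Cr^{-n-1}$ cylinders $Q_r$ centered on it. In each of them, by the maximal inequality, \eqref{slab} fails only at times in a set of length $CNr^2/M_0$. So \eqref{slab} fails on a part of $\Gamma_N$ of $\mm$-measure at most $CN^2/M_0$. By Fatou's lemma, the same bound holds for the part where it fails for all small dyadic $r$. Now let $M_0\to\infty$.

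Fix a countable family of closed spherical caps $\Xi$, with dense centers and radii, that includes the whole sphere $\mathbb S$. From now on $p$ satisfies \eqref{slab} and the density hypothesis. We also assume that it satisfies \eqref{leb} for each set containing it among the $T(W,\Xi,M)$ and the complements of the $T(W,\Xi)$. Since $\mm\le C\mu$, we have in particular
\begin{equation}\label{member}
\limsup_{r\to0}\frac{\mm(T(W,\Xi)\cap Q_r(p))}{r^{n+1}}>0\quad\Longrightarrow\quad p\in T(W,\Xi).
\end{equation}

\emph{Step 2: touching from one side.} Let $r$ be as in \eqref{slab}. By Proposition \ref{density}, the spatial projection of $\Gamma\cap(B_{3r/2}(x)\times[t-\kappa^2r^2,t])$ is covered by $CM_0\kappa^{1-n}$ balls of radius $\kappa r$. The concentric balls of radius $4\kappa r$ have total volume at most $CM_0\kappa r^n$. For a small fixed $\kappa$, they miss some point $y_0\in\Omega(t)\cap B_r(x)$. So Lemma \ref{contact} applies at scale $r$ with $W=\Omega$. By \eqref{member} with $\Xi=\mathbb S$, the point $p$ is $M$-touched by $\Omega$ in some direction $\nu$.

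\emph{Step 3: flatness.} Let $\Xi$ be one of our caps containing $\nu$, and let $S=T(\Omega,\Xi,M)$. By \eqref{leb} and Proposition \ref{density}, each point of $\Gamma\cap Q_r(p)$ is within parabolic distance $o(r)$ of $S$. If $(y,s)\in S\cap Q_{2r}(p)$ is touched in the direction $\tilde\nu\in\Xi$, then
$$(y-x)\cdot\nu\le CMr^2,\qquad(x-y)\cdot\tilde\nu\le CMr^2 .$$
Since $\Xi$ can be arbitrarily small, we conclude that
\begin{equation}\label{flat}
\Gamma\cap Q_r(p)\subset\{(y,s):|(y-x)\cdot\nu|\le o(r)\}.
\end{equation}

\emph{Step 4: touching from the other side.} The part of $Q_r(p)$ on the side $-\nu$ of this slab lies in a single phase $W$, which is the same for all small $r$. Suppose $W=Z$. For $|s-t|\le16r^2$, apply \eqref{flat} at all scales between $r$ and a small fixed scale. It shows that $Z(s)$ contains a truncated cone of fixed size, as close to a half-space as we like, with vertex within $r$ of $x$. A cone barrier gives $u^j\le Cr^{3/4}\le\sqrt r$ on $Q_{4r}(p)$.

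So for either phase, Lemma \ref{contact} applies at all small scales with $y_0=-\nu$. By \eqref{flat}, the directions it produces are within $C\sqrt\kappa$ of $-\nu$. By \eqref{member}, $p$ is touched by $W$ in a direction as close to $-\nu$ as we wish.

\emph{Step 5: the expansion.} We have shown that $p$ lies in one of countably many sets
$$S=T(\Omega,\{\nu_n\le-\tfrac12\},M)\cap T(W,\{\nu_n\ge\tfrac12\},M),$$
where $e_n$ ranges over a countable dense set of directions. It remains to prove \eqref{twice} at almost every point of such an $S$. We work in a neighborhood that is small in terms of $M$. There, for each $(y,s)\in S$, all points $(x,t)\in\Gamma$ satisfy
$$\xi_-\cdot(x'-y')-CM\big(|x'-y'|^2+|t-s|\big)\le x_n-y_n\le\xi_+\cdot(x'-y')+CM\big(|x'-y'|^2+|t-s|\big)$$
for some $|\xi_\pm|\le2$. Let $g_-$ be the supremum of the resulting lower bounds for $x_n$, and $g_+$ the infimum of the upper bounds. Then $\Gamma\subset\{g_-\le x_n\le g_+\}$, and $S$ lies on both graphs.

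The functions $g_-$ and $-g_+$ are semiconvex in $x'$ and Lipschitz in $t$. A function that is convex in space and monotone in time has, almost everywhere, a Taylor expansion with error $o(|x'|^2+|t|)$ \cite[Appendix 2]{Krylov}. Hence so do $g_\pm$. At almost every point of the projection of $S$, the two expansions agree, by the Lebesgue density theorem for parabolic cylinders. The exceptional part of $S$ is $\mm$-null, because $g_-$ is Lipschitz in $x'$. At the other points, a rotation removes the linear term and gives \eqref{twice}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
A subsequence of the approximate flows defining $E(t)$ gives a limit flow, and Corollary \ref{finite} yields the first assertions. We prove (1) and (2) for any limit flow. Note that $\partial A(t)\subset\Gamma(t)$.

The set $\Omega(t)$ has finite perimeter. By Federer's theorem \cite{Maggi}, its density exists and is $0$, $1/2$ or $1$ at $\HH$-almost every point. So Proposition \ref{ae} applies, for almost every $t$, at almost every point of $\partial A(t)\cap\Dout$ where $A(t)$ has positive upper density. These points are regular by Theorem \ref{point}. This proves (2).

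The regular set is open by definition. Let $(x,t)$ be a free boundary point, and take $y_0\in A(t)$ with $r=|y_0-x|$ small. Since $A$ is open, Lemma \ref{contact} applies at scale $r$, for some $\kappa$, with a cylinder contained in $A$. The touching balls it produces meet this cylinder, so they lie in $A$. Hence the slices of $A$ have lower density at least $1/2$ on a subset of $\Gamma\cap Q_{3r}(x,t)$ of positive $\mm$-measure. By (2), this subset contains regular points. This proves (1).
\end{proof}

\section{The minimal barrier}

We recall the definition from \cite{Yu}, with $\Dout=\R^n$. A \emph{smooth flow} is a family of smooth compact sets $f(t)$, $t\in[a,b]$, that contain $K$ in their interior and solve \eqref{flow}. A \emph{barrier} is a family of bounded sets $\Psi(t)$, containing $K$ in their interior, such that $f(a)\subset\Psi(a)$ implies $f(b)\subset\Psi(b)$ for every smooth flow. The \emph{minimal barrier} $\MB(t)$ is the intersection of all barriers with $\Psi(0)\supset E_0$.

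We use two known results. The first is that a smooth flow starts from each smooth compact set containing $K$ in its interior \cite[Theorem 1.1]{Yu}. The existence time and the bounds given by the contraction argument there are uniform over a compact smooth family of initial sets.

The second is the inclusion principle of Cardaliaguet-Ley \cite[Section 4]{CL}. Let $\mathcal K\subset\R^n\times[0,\infty)$ be bounded in space, with $K$ in the interior of each slice. Let $\widehat{\mathcal K}$ be the closure of its complement. A space-time set is \emph{left lower semicontinuous} if each of its points at a time $t>0$ is a limit of its points at times $s$, as $s\uparrow t$. Below, test domains are $C^2$ moving domains containing $K$, and $u$ is their own potential.
\begin{itemize}
\item $\mathcal K$ is a \emph{$\lambda$-subsolution} if it is left lower semicontinuous, and $V\le\lambda u_\nu^2-H$ wherever a test domain containing $\mathcal K$ touches it at a positive time.
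\item $\mathcal K$ is a \emph{$\lambda$-supersolution} if $\widehat{\mathcal K}$ is left lower semicontinuous, and $V\ge\lambda u_\nu^2-H$ wherever a test domain contained in $\mathcal K$ touches $\widehat{\mathcal K}$ at a positive time.
\end{itemize}
The principle states the following. Let $\mathcal K_1$ be a $\lambda_1$-subsolution and $\mathcal K_2$ a $\lambda_2$-supersolution, with $0<\lambda_1<\lambda_2$. If $\overline{\mathcal K_1}$ and $\widehat{\mathcal K_2}$ are disjoint at time $0$, then they are disjoint at all times.

We run the scheme in a ball $B_{2R}$, so large that the approximate flows stay in $B_R$ by Lemma \ref{balls}(4).

\begin{lem}\label{isbarrier}
For a limit flow, $\Omega\cup\Gamma$ satisfies the conditions for a $1$-subsolution at all positive times. If each compact subset of $E_0$ is eventually contained in the initial sets, then $\Omega$, with $\Omega(0)=E_0$, is a barrier.
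\end{lem}

\begin{proof}
By Lemma \ref{balls}(2) and (3), both $Z\cup\Gamma$ and $\Omega\cup\Gamma$ are left lower semicontinuous. Suppose a test domain $G$ contains $\Omega\cup\Gamma$ up to time $t$, and touches it at that time. At times tending to $t$, the maximum principle bounds $u^j$ by the potential of $G(t)$ plus $o(1)$. Lemmas \ref{test} and \ref{slope} give $V\le u_\nu^2-H$ at the contact point. In the same way, $V\ge u_\nu^2-H$ if $G$ lies in $\Omega$ up to time $t$ and touches $\Gamma$ at that time.

Let $f$ be a smooth flow with $f(a)\subset\Omega(a)$, and let $G(t)$ be the open neighborhood of $f(t)$ of width $\varepsilon e^{-Ct}$. The quantity $u_\nu^2-H$ changes by $O(s)$ on parallel sets at distance $s$. So for large $C$ and small $\varepsilon$, the domain $G$ satisfies $V<u_\nu^2-H$. We have $\overline{G(t)}\subset\Omega(t)$ for $t$ near $a$; when $a=0$ this follows from Lemma \ref{balls}(2). Suppose this inclusion fails at a first time $t$. Then $G(t)\subset\Omega(t)$ by left lower semicontinuity, so $G$ touches $\Gamma$ from inside. This contradicts the previous paragraph.
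\end{proof}

In particular $\MB(t)\subset B_R$.

\begin{lem}\label{issuper}
The set $\MB$ is a $1$-supersolution, and $\widehat\MB(0)\cap E_0=\emptyset$.
\end{lem}

\begin{proof}
As an intersection of barriers, $\MB$ satisfies the comparison with smooth flows. For small $\delta$, the closed $\delta$-neighborhood $K_\delta$ of $K$ has $u_\nu^2-H>0$. The smooth flow from it therefore contains it for a short time. Restarting this flow repeatedly shows that $K_\delta\subset\MB(t)$ for all $t$.

The flow from $K_{\delta/2}$, together with a disjoint ball shrinking by mean curvature, is a smooth flow for a short time. So if $x$ is not interior to $K_\delta$, $r$ is small and $\overline{B_r}(x)\subset\MB(s)$, then $B_{r/2}(x)\subset\MB(t)$ for $s\le t\le s+c(r)$. This gives the left lower semicontinuity of $\widehat\MB$ and the statement at time $0$.

Suppose a test domain $G\subset\MB$ touches $\widehat\MB$ at $(x,t)$ with velocity $V<u_\nu^2-H$. Choose a smooth compact set $G_0\subset\overline{G(t)}$ that meets $\partial G(t)$ only at $x$. If it is close to $G(t)$ in $C^2$, then its own value of $u_\nu^2-H$ at $x$ exceeds $V+2\varepsilon$ for some $\varepsilon>0$. Let $G_\tau$ be the set where the signed distance to $G_0$ is at most $-(V+\varepsilon)\tau$. For small $\tau$ we have $G_\tau\subset G(t-\tau)$.

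The smooth flows starting from $G_\tau$ at time $t-\tau$ exist for a uniform time, with uniform bounds, and they stay in $\MB$. At time $t$ their signed distance at $x$ is at most $-\varepsilon\tau+o(\tau)$. So $(x,t)$ is an interior point of $\MB$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{barrier}]
For large $i$, cover $\partial E_0$ by finitely many open balls of radii $r_l<1/i$ with $\sum r_l^{n-1}\le C$. Remove their closures from $E_0$. This gives sets $E_0^i\subset\subset E_0$ of bounded energy, which eventually contain each compact subset of $E_0$.

For fixed $i$, take a limit flow $(\Omega^i,\Gamma^i,Z^i)$ with initial set $E_0^i$ and data $(1-1/i)\phi$. Extend $\Omega^i\cup\Gamma^i$ by $\overline{E_0^i}$ at time $0$. The resulting set is closed by Lemma \ref{balls}(3), and it is a $(1-1/i)^2$-subsolution by Lemma \ref{isbarrier}. By Lemma \ref{issuper} and the inclusion principle, it lies in the interior of $\MB$. Hence one of the approximate flows defining it, with step less than $1/i$, is contained in $\MB(t)$ for $1/i\le t\le i$.

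A subsequence of these selected flows defines a limit flow $(\Omega,\Gamma,Z)$ with $\Omega(t)\subset\MB(t)$ for all $t>0$. By Lemma \ref{isbarrier}, $\Omega$ is a barrier, so $\MB(t)\subset\Omega(t)$ as well. Thus $\MB=\Omega$ for positive times. Corollary \ref{finite} and the proof of Theorem \ref{main} give the remaining assertions.
\end{proof}

\end{document}
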